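\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prop}[lma]{Proposition}
\newcounter{theoremintro}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{thmintro}[theoremintro]{Theorem}
\newtheorem{corintro}[theoremintro]{Corollary}
\theoremstyle{definition}
\newtheorem{quesintro}[theoremintro]{Question}
\newtheorem{df}[lma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathcal{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Prob}{\mathrm{Prob}}
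\newcommand{\un}[1]{\|#1\|_{2,u}}

\title[Equivariant $\Z$-stability is not a tracial property]{Equivariant $\Z$-stability of actions of nonamenable groups is not a tracial property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the tracial criteria for $\Z$-stability of crossed products, and for equivariant $\Z$-stability, fail for every nonamenable group. Given such a group $G$ and any action on a compact metrizable space $Y$, we construct a strongly outer, equivariantly McDuff action on a stably finite classifiable $C^*$-algebra whose trace space is equivariantly $\Prob(Y)$ and whose crossed products are not $\Z$-stable. In particular, every exact nonamenable group has a tracially amenable action on a classifiable $C^*$-algebra which is not equivariantly $\Z$-stable. For nonabelian free groups we prove more: every action on every stably finite classifiable $C^*$-algebra loses equivariant $\Z$-stability after a perturbation which is approximately inner in norm and inner on the uniform tracial completion.
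\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Call a $C^*$-algebra \emph{classifiable} if it is simple, separable, unital, nuclear, $\Z$-stable and satisfies the UCT. An action $\alpha\colon G\to\Aut(A)$ of a countable discrete group is \emph{equivariantly $\Z$-stable} if it is cocycle conjugate to $\alpha\otimes\mathrm{id}_{\Z}$. This is the dynamical form of the regularity hypothesis in the classification theorem, and it makes both crossed products $\Z$-stable.

For stably finite $A$, the approach initiated by Matui and Sato \cite{MS} has two steps. One first finds approximately central and approximately invariant matrix algebras which are unital up to a tracially small error; this is a \emph{McDuff property} of the action. A comparison argument then removes the error. Gardella, Geffen, Naryshkin and Vaccaro \cite[Theorem~B]{GGNV} proved that, when $G$ is amenable and the action is outer, the McDuff property with respect to the invariant traces alone gives a $\Z$-stable crossed product. Szab\'o \cite{Sz} had conjectured that all actions of amenable groups on simple nuclear $\Z$-stable $C^*$-algebras are equivariantly $\Z$-stable. After partial results such as \cite{GHV,SW}, the unital stably finite case was established in the recent preprint \cite{OAI}.

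Gardella \cite{G} has since carried this beyond amenable groups. He shows that every \emph{amenable} action on a classifiable $C^*$-algebra is equivariantly $\Z$-stable. He also shows that the first step succeeds for every \emph{tracially amenable} action, that is, whenever the induced action on the trace space $T(A)$ is topologically amenable. This leaves the second step.

\begin{quesintro}\label{qA}
Let $\alpha$ be an outer action of a countable discrete group on a stably finite classifiable $C^*$-algebra. Does the McDuff property imply that $\alpha$ is equivariantly $\Z$-stable, or at least that its reduced crossed product is $\Z$-stable? Does tracial amenability?
\end{quesintro}

Two earlier families of examples are relevant, and neither decides the question. Gardella and Lupini \cite{GL} showed that Bernoulli shifts of nonamenable groups on $\Z$ are not equivariantly $\Z$-stable. Their obstruction is a spectral gap in the tracial representation, so those actions already fail the McDuff property. Gardella, Kranz and Vaccaro \cite[Example~A]{GKV} found tracially amenable actions of free groups on simple AF-algebras without equivariant property (SI), which is the comparison principle normally used in the second step. Those actions are nevertheless equivariantly $\Z$-stable.

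We answer Question~\ref{qA} in the negative for every nonamenable group. Moreover, no assumption on the dynamics on a Bauer trace simplex can restore a positive answer.

\begin{thmintro}[Theorem~\ref{thm:main}]\label{tB}
Let $G$ be a countable nonamenable group acting on a nonempty compact metrizable space $Y$. Then there are a stably finite classifiable $C^*$-algebra $A$ and a strongly outer action $\alpha\colon G\to\Aut(A)$ such that
\begin{enumerate}
\item $T(A)$ is equivariantly affinely homeomorphic to $\Prob(Y)$,
\item $\alpha$ is equivariantly McDuff, and
\item the central sequence algebra of $A\rtimes_{\alpha,r}G$ has a character.
\end{enumerate}
In particular, $\alpha$ is not equivariantly $\Z$-stable, and neither its reduced nor its full crossed product is $\Z$-stable.
\end{thmintro}

Taking $Y$ to be a point, we find that the main theorem of \cite{GGNV} characterizes amenability.

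\begin{corintro}[Corollary~\ref{cor:char}]
A countable group $G$ is amenable if and only if $A\rtimes_{\alpha,r}G$ is $\Z$-stable for every outer action $\alpha$ on a stably finite classifiable $C^*$-algebra $A$ which has the McDuff property with respect to invariant traces.
\end{corintro}

Taking $Y$ to be an amenable $G$-space, we find that amenability cannot be weakened to tracial amenability in \cite[Theorem~A]{G}, for any exact nonamenable group.

\begin{corintro}[Corollary~\ref{cor:tram}]
Every countable, exact, nonamenable group has a strongly outer, tracially amenable action on a stably finite classifiable $C^*$-algebra which is not equivariantly $\Z$-stable. If the group contains $\F_2$, the reduced crossed product is simple and purely infinite, but not $\Z$-stable.
\end{corintro}

Our obstruction is a spectral gap in a representation which need not come from a trace. The difficulty is to make it coexist with prescribed trace dynamics. For example, if $Y$ is an amenable $G$-space, we need a simple stably finite algebra with an invariant state but no invariant trace. We find it inside the Bernoulli shift on an infinite tensor product of copies of $\cO_2$. Each generating isometry receives a weight which is a continuous function on $Y$, and we keep the monomials of total weight one. The resulting subalgebra inherits an invariant product state, and the Cuntz relations force its traces to be the probability measures on $Y$. This is a function-valued version of the familiar relation between KMS states of quasi-free flows and traces on their fixed point algebras. The McDuff property is then added by an inductive limit which confines the spectral gap to tracially small corners. Hiding an obstruction to $\Z$-stability in such corners is an idea that appears, in a different form, in work of Niu and Wang \cite{NW}.

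For free groups one can prescribe the algebra, the action on $K$-theory, and the action on the whole uniform tracial completion up to an inner perturbation.

\begin{thmintro}[Theorem~\ref{thm:free}]\label{tE}
Let $\alpha$ be any action of a free group $\F_n$, with $2\leq n\leq\infty$, on a stably finite classifiable $C^*$-algebra $A$. Then there is an action $\beta\colon\F_n\to\Aut(A)$ such that
\begin{enumerate}
\item each $\beta_g\circ\alpha_g^{-1}$ is approximately inner,
\item the extensions of $\alpha$ and $\beta$ to the uniform tracial completion of $A$ differ by a unitary cocycle, and
\item $A\rtimes_{\beta,r}\F_n$ is not $\Z$-stable, and $\beta$ is not equivariantly $\Z$-stable.
\end{enumerate}
\end{thmintro}

For instance, $\F_2$ acts on $\Z$ by automorphisms that become inner on the hyperfinite $\mathrm{II}_1$ factor, in such a way that the action is not equivariantly $\Z$-stable. The proof adapts the back-and-forth method used for the homogeneity of the pure state space in \cite{FKK,KOS}, and builds a ping-pong configuration along the way. The strategy of destroying amenability of a free group action without changing its trace dynamics comes from \cite{GKV}.

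All of our results are obstructions for nonamenable groups. They do not settle the harder problems for amenable groups that are mentioned in \cite{GGNV}, namely preservation of the UCT and the conjecture that free minimal actions have the uniform Rokhlin property. We also do not treat trace simplices that are not Bauer in Theorem~\ref{tB}, and we prove Theorem~\ref{tE} only for groups having $\F_2$ as a free factor.

Section~\ref{s2} fixes terminology, and Section~\ref{s3} explains how a spectral gap produces a character. In Section~\ref{s4} we construct the subalgebras of Bernoulli shifts. Theorem~\ref{tB} and its corollaries are proved in Section~\ref{s5}, and Theorem~\ref{tE} in Section~\ref{s6}.

\section{Preliminaries}\label{s2}

Groups are countable and discrete, and traces are tracial states.

\subsection{Central sequences}
Fix a free ultrafilter $\U$ on $\N$. For a separable unital $C^*$-algebra $B$, let $B_\U$ be its norm ultrapower and let $F(B)=B_\U\cap B'$ be its central sequence algebra. If $D$ is strongly self-absorbing and $K_1$-injective, then $B\cong B\otimes D$ if and only if $D$ embeds unitally in $F(B)$, and this property passes to quotients \cite{TW}. We use this for $D=\Z$ and $D=M_{2^\infty}$.

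\begin{lma}\label{lma:char}
Let $\alpha\colon G\to\Aut(A)$ be an action on a separable unital $C^*$-algebra. If $F(A\rtimes_{\alpha,r}G)$ has a character, then neither crossed product is $\Z$-stable, and $\alpha$ is not equivariantly $\Z$-stable.
\end{lma}
\begin{proof}
Since $\Z$ has no characters, the reduced crossed product is not $\Z$-stable. It is a quotient of the full one. Finally, a cocycle conjugacy between $\alpha$ and $\alpha\otimes\mathrm{id}_\Z$ would induce an isomorphism $A\rtimes_{\alpha,r}G\cong(A\rtimes_{\alpha,r}G)\otimes\Z$.
\end{proof}

\subsection{Tracial properties of actions}
Let $A$ be simple and unital with $T(A)\neq\emptyset$, and set $\un{a}=\sup_{\tau\in T(A)}\tau(a^*a)^{1/2}$. The \emph{uniform tracial completion} of $A$ is the $C^*$-algebra of norm-bounded $\un{\cdot}$-Cauchy sequences modulo null sequences. Automorphisms of $A$ preserve $\un{\cdot}$ and extend to it.

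\begin{df}
An action $\alpha\colon G\to\Aut(A)$ is \emph{equivariantly McDuff} if for every $d\in\N$ there is a completely positive contractive order zero map $\varphi\colon M_d\to F(A)^\alpha$ such that $1-\varphi(1)$ is represented by a sequence which tends to zero in $\un{\cdot}$.
\end{df}

The \emph{McDuff property with respect to invariant traces} of \cite[Definition~4.1]{GGNV} asks that invariant traces exist and that $1-\varphi(1)$ be small for those. An equivariantly McDuff action with an invariant trace therefore has it.

An action is \emph{strongly outer} if, for every $g\neq e$ and every $\alpha_g$-invariant trace $\tau$, the extension of $\alpha_g$ to $\pi_\tau(A)''$ is outer. By \cite{GGKNV}, an action on a separable unital $C^*$-algebra with traces is \emph{tracially amenable} if and only if the induced action on $T(A)$ is topologically amenable.

\section{Spectral gap and characters}\label{s3}

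We will detect characters with the following lemma. It matters that operators from the commutant are allowed.

\begin{lma}\label{lma:rankone}
Let $B$ be a separable unital $C^*$-algebra and let $\pi\colon B\to\mathcal B(H)$ be a unital representation. Suppose that $C^*(\pi(B)\cup\pi(B)')$ contains a positive operator $T$ whose kernel is spanned by a unit vector $\xi$, and which is bounded below on $\xi^\perp$. Then $F(B)$ has a character.
\end{lma}
\begin{proof}
The projection $p$ onto $\C\xi$ is a continuous function of $T$. The operators $y$ such that $\lim_{n\to\U}\|[\pi(x_n),y]\|=0$ for all $(x_n)_n\in F(B)$ form a $C^*$-algebra. It contains $\pi(B)$ and $\pi(B)'$, and hence it contains $p$. It follows that the state $(x_n)_n\mapsto\lim_{n\to\U}\langle\pi(x_n)\xi,\xi\rangle$ is multiplicative.
\end{proof}

For a unitary representation $W$ of $G$ and a finite set $S\subseteq G$, write
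\[\Delta_{W}=\sum_{s\in S}(1-W_s)^*(1-W_s).\]
If $G$ is nonamenable, then by Kesten's theorem there are $S$ and $\kappa>0$ with $\Delta_\lambda\geq\kappa$, where $\lambda$ is the left regular representation. If $G$ is finitely generated, then $S$ can be any finite generating set. We always choose $S$ and $\kappa$ in this way.

\begin{lma}\label{lma:gap}
Let a nonamenable group $G$ act on a set $J$ with amenable stabilizers. Let $W$ be a unitary representation of $G$ on $\bigoplus_{j\in J}H_j$ with $W_gH_j=H_{gj}$ for all $g$ and $j$. Then $\Delta_W\geq\kappa$.
\end{lma}
\begin{proof}
Given $\zeta=(\zeta_j)_j$, define $f\in\ell^2(J)$ by $f(j)=\|\zeta_j\|$. Then $\|f\|=\|\zeta\|$ and $\|s\cdot f-f\|\leq\|W_s\zeta-\zeta\|$. Since the stabilizers are amenable, $\ell^2(J)$ is weakly contained in $\lambda$. Thus $\sum_{s\in S}\|s\cdot f-f\|^2\geq\kappa\|f\|^2$.
\end{proof}

\section{Stably finite subalgebras of Bernoulli shifts}\label{s4}

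In this section $G$ is an infinite group acting on a nonempty compact metrizable space $Y$. We realize $\Prob(Y)$ as the trace space of a classifiable invariant subalgebra of a Bernoulli shift.

\subsection{The construction}
Choose a countable, dense, $G$-invariant, unital $\mathbb Q$-subalgebra $R\subseteq C(Y,\mathbb R)$ which contains the inverse of each of its nowhere vanishing elements. Set
\[\cP=\{u\in R\colon 0<u(y)<1\text{ for all }y\in Y\}\quad\text{and}\quad I=G\times\cP.\]
We call the elements of $I$ \emph{sites}. The group acts freely on $I$ by $g\cdot(h,u)=(gh,g\cdot u)$. Let
\[\cO=\bigotimes_{i\in I}\cO_2,\]
and let $\sigma\colon G\to\Aut(\cO)$ be the action which permutes the tensor factors.

A \emph{multiword} is a family $\mu=(\mu_i)_{i\in I}$ of finite words in $\{0,1\}$, all but finitely many of them empty. Multiwords are concatenated site by site. Each one determines an isometry $s_\mu=\bigotimes_is_{\mu_i}\in\cO$, and we write $p_\mu=s_\mu s_\mu^*$. At the site $(h,u)$, give the letter $0$ the weight $u$ and the letter $1$ the weight $1-u$. The \emph{weight} $w(\mu)\in R$ is the product of the weights of all letters of $\mu$. The weights that occur are exactly the elements of $\cP\cup\{1\}$, and $w(g\cdot\mu)=g\cdot w(\mu)$.

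\begin{df}
We define $C_Y=\overline{\mathrm{span}}\{s_\mu s_\nu^*\colon w(\mu)=w(\nu)\}\subseteq\cO$.
\end{df}

Let $\Lambda$ be the multiplicative group of strictly positive elements of $R$. The compact group $\widehat\Lambda$ acts on $\cO$ by $\chi\cdot s_\mu=\chi(w(\mu))s_\mu$, and $C_Y$ is the fixed point algebra. In particular, $C_Y$ is a unital $C^*$-subalgebra. It is clearly $\sigma$-invariant.

We also use a groupoid model; see \cite{Ren}. Let $X=\prod_{i\in I}\{0,1\}^{\N}$, and let $|\mu|\in\bigoplus_I\mathbb Z$ record the lengths of the words in $\mu$. Then $\cO$ is the $C^*$-algebra of the second countable Hausdorff \'etale groupoid
\[\mathfrak G=\{(\mu x,|\mu|-|\nu|,\nu x)\colon x\in X,\ \mu,\nu\text{ multiwords}\}.\]
This groupoid is amenable, being an increasing union of open subgroupoids, each of which is a product of a space with finitely many Cuntz groupoids. The formula $(\mu x,|\mu|-|\nu|,\nu x)\mapsto w(\mu)/w(\nu)$ defines a continuous cocycle $\mathfrak G\to\Lambda$. Its kernel $\mathfrak H$ is a clopen, hence amenable, subgroupoid with $C^*_r(\mathfrak H)=C_Y$.

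\begin{prop}\label{prop:class}
The $C^*$-algebra $C_Y$ is classifiable.
\end{prop}
\begin{proof}
Amenability of $\mathfrak H$ gives nuclearity, and also the UCT by \cite{Tu}. A point of $X$ with no eventually periodic coordinate has trivial isotropy, and such points are dense. For simplicity of $C_Y$, it is therefore enough to show that $\mathfrak H$ is minimal \cite{BCFS}.

Let $x\in X$ and let $\mu$ be a multiword. Choose $n\geq1$ with $2^{-n}<\min_Yw(\mu)$. Let $\nu$ consist of the first $n$ letters of $x$ at the site $(e,\frac12)$. Then $w(\nu)=2^{-n}$, and $x=\nu x'$ for some $x'\in X$. The function $v=2^{-n}/w(\mu)$ belongs to $\cP$. Let $\rho$ be the single letter $0$ at the site $(e,v)$. Since $w(\mu\rho)=w(\nu)$, the point $\mu\rho x'$ lies in the $\mathfrak H$-orbit of $x$. Thus this orbit meets every cylinder set.

At a site $(h,\frac12)$ the two letters have the same weight, so $C_Y$ contains the unital copy of $M_2$ spanned by the elements $s_as_b^*$ at that site, for $a,b\in\{0,1\}$. There are infinitely many such sites. Discarding more and more of them, we obtain asymptotically central unital copies of $M_{2^\infty}$. Hence $C_Y\cong C_Y\otimes M_{2^\infty}$, which is $\Z$-stable.
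\end{proof}

\subsection{Traces}
The next proposition is the reason for our choice of weights.

\begin{prop}\label{prop:traces}
For every $m\in\Prob(Y)$ there is a trace $\tau_m$ on $C_Y$ with
\begin{equation}\label{eq:tau}
\tau_m(s_\mu s_\nu^*)=\delta_{\mu,\nu}\int_Yw(\mu)\,dm
\end{equation}
whenever $w(\mu)=w(\nu)$. The map $m\mapsto\tau_m$ is an equivariant affine homeomorphism $\Prob(Y)\to T(C_Y)$. In particular, $C_Y$ is stably finite.
\end{prop}
\begin{proof}
For $y\in Y$, consider the product measure on $X$ which gives the cylinder set of $\mu$ the mass $w(\mu)(y)$. It is $\mathfrak H$-invariant. Integrating these measures against $m$, and composing with the canonical conditional expectation onto $C(X)$, gives $\tau_m$. The map $m\mapsto\tau_m$ is continuous, affine and equivariant. It is injective because $\cP$ spans a dense subspace of $C(Y)$. We prove that it is surjective.

Let $\tau\in T(C_Y)$. If $w(\mu)=w(\nu)$, then $p_\mu$ and $p_\nu$ are equivalent in $C_Y$. Hence there is a function $\ell\colon\cP\cup\{1\}\to[0,1]$ with $\tau(p_\mu)=\ell(w(\mu))$ for all $\mu$. Suppose that $a,b\in\cP$ and $a+b\in\cP\cup\{1\}$. Choose $\mu$ with $w(\mu)=a+b$. Append the letter $0$ or $1$ to $\mu$ at the site $(e,a/(a+b))$. This gives multiwords $\mu'$ and $\mu''$ of weights $a$ and $b$, and $p_\mu=p_{\mu'}+p_{\mu''}$. Therefore
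\[\ell(a+b)=\ell(a)+\ell(b).\]
For strictly positive $f\in R$, the number $L(f)=n\ell(f/n)$ is thus independent of the integer $n>\max f$. The map $L$ is additive and nonnegative, and $L(1)=1$. It extends by differences to a $\mathbb Q$-linear functional on $R$ with $|L(f)|\leq\|f\|$, and then by continuity to a state on $C(Y)$. This state is given by a measure $m$, for which \eqref{eq:tau} holds with $\tau$ in place of $\tau_m$ whenever $\mu=\nu$.

Now let $\mu\neq\nu$ have the same weight, and choose a site $i=(h,u)$ with $\mu_i\neq\nu_i$. For $n\in\N$ we have
\[s_\mu s_\nu^*=\sum_\rho s_{\mu\rho}s_{\nu\rho}^*,\]
where $\rho$ ranges over the words of length $n$ at the site $i$. The trace of a summand vanishes unless $p_{\mu\rho}p_{\nu\rho}\neq0$. In that case one of $\mu_i,\nu_i$ is obtained from the other by appending a nonempty word $\omega$, and $\rho$ is an initial segment of $\omega\omega\omega\cdots$. So at most one summand contributes, and
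\[|\tau(s_\mu s_\nu^*)|\leq\max_\rho\tau(p_{\mu\rho})\leq\max\{\|u\|,\|1-u\|\}^n.\]
Letting $n\to\infty$ gives $\tau(s_\mu s_\nu^*)=0$. Hence $\tau=\tau_m$.
\end{proof}

\subsection{An invariant state}\label{ss:state}
Let $\phi$ be the product over $I$ of the standard KMS state of $\cO_2$. Thus $\phi(s_\mu s_\nu^*)=0$ for $\mu\neq\nu$, and $\phi(p_\mu)=2^{-n}$ if $\mu$ has $n$ letters. This state is $\sigma$-invariant, whether or not $C_Y$ has an invariant trace. Let $(\pi,H_\phi,\xi)$ be its GNS triple, and define $V_g\pi(x)\xi=\pi(\sigma_g(x))\xi$ for $x\in\cO$. As for any infinite tensor product, there is a decomposition
\begin{equation}\label{eq:dec}
H_\phi=\bigoplus_{J\subseteq I\text{ finite}}H_J,\qquad H_\emptyset=\C\xi,\qquad V_gH_J=H_{gJ}.
\end{equation}
Here $H_J$ is spanned by the elementary tensors which are orthogonal to the cyclic vector at the sites in $J$, and equal to it elsewhere.

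Let $z\in C_Y$ be the self-adjoint unitary $s_0s_0^*-s_1s_1^*$ at the site $(e,\frac12)$. By the product structure and \eqref{eq:tau},
\begin{equation}\label{eq:z}
\phi(z\sigma_g(z))=0\quad\text{and}\quad\tau(z\sigma_g(z))=0
\end{equation}
for all $g\neq e$ and all $\tau\in T(C_Y)$. Moreover $\phi(zx)=\phi(xz)$ for all $x\in\cO$. Hence $r\pi(x)\xi=\pi(xz)\xi$ defines a self-adjoint unitary $r\in\pi(\cO)'$.

\section{McDuff actions which are not $\Z$-stable}\label{s5}

To obtain the McDuff property we tensor $C_Y$ with an AF-algebra. Tensoring with the trivial action on a UHF-algebra would make the action equivariantly $\Z$-stable. We therefore twist the connecting maps, so that the invariant central matrix algebras always miss one small corner.

\begin{prop}\label{prop:E}
Let $G$ be an infinite group. There are a simple, separable, unital AF-algebra $E$ with a unique trace, an equivariantly McDuff action $\gamma\colon G\to\Aut(E)$, a projection $q\in E$, and a covariant representation $(\pi',1\otimes U)$ on a Hilbert space $K\otimes H'$, with the following properties.
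\begin{enumerate}
\item We have $H'=\bigoplus_{J'}H'_{J'}$, where $J'$ ranges over the finite subsets of a free $G$-set, and $U_gH'_{J'}=H'_{gJ'}$. The space $H'_\emptyset$ is spanned by a $U$-invariant unit vector $\Omega$.
\item The compression of $\pi'(q)$ to $K\otimes\Omega$ is the projection onto the span of a unit vector $\eta\otimes\Omega$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $D=\bigotimes_{G\times\{0,1,2,\ldots\}}M_2$, with $G$ acting by translation of the first coordinate. Let $\theta\colon D\to D$ be the unital equivariant endomorphism induced by $(g,j)\mapsto(g,j+1)$. Let $\psi$ be the pure product state given by the basis vector $e_0\in\C^2$ at the positions $(g,0)$, and by $e_1$ at all other positions. Denote its GNS triple by $(\pi_\psi,H',\Omega)$, and let $U$ be the associated representation of $G$. Then (1) holds as in \eqref{eq:dec}. Let $q\in D$ be the projection onto $\C e_0$ at the position $(e,0)$. We have $\psi(q)=1$, and $\psi(\theta^j(q))=0$ for $j\geq1$.

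For $n\geq1$, fix a unit vector $\eta_n\in\C^{2^n}$, and let $f_n\in M_{2^n}$ be the projection onto its span. Set $E_0=D$ and $E_n=M_2\otimes M_4\otimes\cdots\otimes M_{2^n}\otimes D$, with $G$ acting on the last factor only. Define unital equivariant embeddings $E_n\to E_{n+1}$ by
\[x\otimes d\mapsto x\otimes f_{n+1}\otimes d+x\otimes(1-f_{n+1})\otimes\theta(d).\]
Let $(E,\gamma)$ be the inductive limit. Each $E_n$ is a UHF-algebra, so $E$ is simple, AF and monotracial.

The corner $1\otimes(1-f_{n+1})M_{2^{n+1}}(1-f_{n+1})\otimes1$ of $E_{n+1}$ is fixed by $G$ and commutes with the image of $E_n$. For $k\in\N$ and large $n$, it contains a copy of $M_k$ whose unit has trace at least $1-k/2^{n+1}$. Thus $\gamma$ is equivariantly McDuff.

Let $K=\bigotimes_{n\geq1}(\C^{2^n},\eta_n)$ and $\eta=\bigotimes_n\eta_n$. For $n\geq0$ and a finite set $L\subseteq\{n+1,n+2,\ldots\}$, put
\[p^n_L=\prod_{i\in L}(1-f_i)\prod_{i>n,\ i\notin L}f_i\in\mathcal B(K).\]
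For fixed $n$, these are orthogonal projections with sum $1$. The representations
\[\pi'_n(x\otimes d)=\sum_Lxp_L^n\otimes\pi_\psi(\theta^{|L|}(d))\]
of $E_n$ are compatible with the connecting maps, as one sees by splitting the sum according to whether $n+1\in L$. They define a representation $\pi'$ of $E$, which is covariant for $1\otimes U$. The compression of $\pi'(q)$ to $K\otimes\Omega$ is $\sum_L\psi(\theta^{|L|}(q))p_L^0=p_\emptyset^0$, which is the projection onto $\C\eta$.
\end{proof}

The last part of the next proof follows the pattern of the classical proof that Bernoulli crossed products by nonamenable groups are full factors.

\begin{thm}\label{thm:main}
Let $G$ be a nonamenable group acting on a nonempty compact metrizable space $Y$. Set $A=C_Y\otimes E$ and $\alpha=\sigma\otimes\gamma$. Then $A$ is classifiable and stably finite, and $T(A)\cong\Prob(Y)$ equivariantly. The action $\alpha$ is strongly outer and equivariantly McDuff, and $F(A\rtimes_{\alpha,r}G)$ has a character.
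\end{thm}
\begin{proof}
The assertions about $A$ and $T(A)$, and the McDuff property, follow from Propositions~\ref{prop:class}, \ref{prop:traces} and~\ref{prop:E}.

Let $g\neq e$ and $\tau\in T(A)$. As $h\to\infty$ in $G$, the unitaries $z_h=\sigma_h(z)\otimes1$ form a central sequence in $A$. By \eqref{eq:z}, we have $\|\alpha_g(z_h)-z_h\|_{2,\tau}=\sqrt2$ for all $h$. An inner automorphism of $\pi_\tau(A)''$ would fix this sequence asymptotically in $\|\cdot\|_{2,\tau}$. Hence $\alpha$ is strongly outer.

Set $B=A\rtimes_{\alpha,r}G$ and $H=H_\phi\otimes K\otimes H'\otimes\ell^2(G)$. By Fell's absorption principle, $B$ is represented on $H$ by
\[a\otimes b\mapsto\pi(a)\otimes\pi'(b)\otimes1\quad\text{and}\quad u_g\mapsto V_g\otimes1\otimes U_g\otimes\lambda_g.\]
We identify elements of $B$ with their images. The commutant of $B$ contains the right regular representation on the last factor. It also contains the self-adjoint unitary
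\[\widetilde r=\sum_{g\in G}V_grV_g^*\otimes1\otimes1\otimes e_{g,g},\]
where $e_{g,g}$ is the projection onto $\C\delta_g$. Indeed, each $V_grV_g^*$ commutes with $\pi(\cO)$, and conjugation by $u_h$ permutes the summands. Let $c$ be the conjugation representation of $G$ on $\ell^2(G)$. It follows that $C^*(B\cup B')$ contains the unitaries
\[W_g=V_g\otimes1\otimes U_g\otimes c_g\]
and the self-adjoint unitary $Z=(z\otimes1)\widetilde r$. It therefore contains the positive operator
\[T=\Delta_W+(1-1\otimes q)+(1-Z).\]
Each of the three summands annihilates $\xi_0=\xi\otimes\eta\otimes\Omega\otimes\delta_e$. We show that $T$ is bounded below on $\xi_0^\perp$.

Let $P_0\geq P_1\geq P_2$ be the projections onto the subspaces
\[\xi\otimes K\otimes\Omega\otimes\ell^2(G),\qquad\xi\otimes\eta\otimes\Omega\otimes\ell^2(G),\qquad\C\xi_0.\]
The range of $1-P_0$ is the direct sum of the spaces $H_J\otimes K\otimes H'_{J'}\otimes\ell^2(G)$ with $(J,J')\neq(\emptyset,\emptyset)$. These spaces are permuted by $W$. The stabilizers are finite, because $J$ and $J'$ are finite subsets of free $G$-sets. By Lemma~\ref{lma:gap},
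\begin{equation}\label{eq:1}
\Delta_W\geq\kappa(1-P_0).
\end{equation}
Proposition~\ref{prop:E}(2) gives
\begin{equation}\label{eq:2}
P_0(1\otimes q)P_0=P_1.
\end{equation}
Finally, $Z$ is diagonal with respect to the basis of $\ell^2(G)$, and
\[\langle\pi(z)V_grV_g^*\xi,\xi\rangle=\phi(z\sigma_g(z)).\]
This equals $1$ if $g=e$, and $0$ otherwise by \eqref{eq:z}. Hence
\begin{equation}\label{eq:3}
P_1ZP_1=P_2.
\end{equation}

Let $(\zeta_n)_n$ be unit vectors with $\langle T\zeta_n,\zeta_n\rangle\to0$. Then the expectation of each summand of $T$ tends to zero. From \eqref{eq:1} we get $\|P_0\zeta_n\|\to1$. Then \eqref{eq:2} gives $\|P_1\zeta_n\|\to1$, and \eqref{eq:3} gives $\|P_2\zeta_n\|\to1$. So $T$ is bounded below on $\xi_0^\perp$, and Lemma~\ref{lma:rankone} applies.
\end{proof}

Together with Lemma~\ref{lma:char}, this proves Theorem~\ref{tB}.

\begin{cor}\label{cor:char}
A countable group $G$ is amenable if and only if every outer action of $G$ on a stably finite classifiable $C^*$-algebra which has the McDuff property with respect to invariant traces has a $\Z$-stable reduced crossed product.
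\end{cor}
\begin{proof}
For amenable $G$ this is \cite[Theorem~B]{GGNV}. For nonamenable $G$, apply Theorem~\ref{thm:main} with $Y$ a point. The unique trace of $A$ is invariant, so $\alpha$ has the McDuff property with respect to invariant traces.
\end{proof}

\begin{cor}\label{cor:tram}
Let $G$ be exact and nonamenable. Then $G$ has a strongly outer, tracially amenable action $\alpha$ on a stably finite classifiable $C^*$-algebra $A$ such that $A\rtimes_{\alpha,r}G$ is not $\Z$-stable and $\alpha$ is not equivariantly $\Z$-stable. If $G$ contains $\F_2$, then $A\rtimes_{\alpha,r}G$ is simple and purely infinite.
\end{cor}
\begin{proof}
By \cite{Oz}, the group $G$ acts amenably on some compact metrizable space $Y$. If continuous maps $m_n\colon Y\to\Prob(G)$ witness this, then the maps $\nu\mapsto\int_Ym_n\,d\nu$ witness amenability of the action on $\Prob(Y)$. The action given by Theorem~\ref{thm:main} is thus tracially amenable, and Lemma~\ref{lma:char} applies to it. The last assertion is the main result of \cite{GGKNV}: outer, tracially amenable actions of groups containing $\F_2$ on simple, unital, $\Z$-stable $C^*$-algebras have simple, purely infinite reduced crossed products.
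\end{proof}

\section{Perturbing actions of free groups}\label{s6}

Throughout this section, $A$ is simple, separable, unital, nuclear, quasidiagonal and infinite-dimensional. Then $A$ has a trace. Every stably finite classifiable $C^*$-algebra is of this form, by \cite{TWW}. We fix an irreducible representation and regard $A$ as a subalgebra of $\mathcal B(H)$. The space $H$ is separable and infinite-dimensional, and $A$ contains no nonzero compact operator. We use three standard facts.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} (Voiculescu; see \cite[Section~7.2]{BO}.) Every finite-rank projection on $H$ is dominated by finite-rank projections which commute arbitrarily well with a given finite subset of $A$.
\item\label{F2} (Glimm's lemma for matrices; see \cite[Section~II.5]{Dav}.) Let $\Phi\colon A\to M_k$ be unital and completely positive, and let $H_0\subseteq H$ be finite-dimensional. Then there are isometries $w_n\colon\C^k\to H_0^\perp$ with $w_n^*aw_n\to\Phi(a)$ for all $a\in A$.
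\item\label{F3} (Haagerup's approximate diagonal \cite{Haa}, normalized.) For every finite $\cF\subseteq A$ and $\ep>0$, there are $x_1,\ldots,x_N\in A$ with $\sum_jx_jx_j^*=1$ and $\|[a,\sum_jx_jbx_j^*]\|\leq\ep\|b\|$ for all $a\in\cF$ and $b\in A$.
\end{enumerate}

\subsection{Central and tracially small transitivity}
We need versions of the transitivity arguments of \cite{FKK,KOS} which also control the uniform trace norm.

\begin{lma}\label{lma:kap}
For every self-adjoint $k\in\mathcal B(H)$ there are self-adjoint $c_n\in A$ with $\|c_n\|\leq\|k\|$, such that $c_n\to k$ strongly and $\un{c_n}\to0$.
\end{lma}
\begin{proof}
Fix $\ep>0$ and finitely many vectors of $H$. Let $\mathcal C$ be the convex set of self-adjoint $c\in A$ with $\|c\|\leq\|k\|$ and $\|(c-k)\zeta\|\leq\ep$ for each of these vectors $\zeta$. Let $\tau\in T(A)$. The identity representation and $\pi_\tau$ are disjoint, since $\mathcal B(H)$ is an infinite factor and $\pi_\tau(A)''$ is finite. Kaplansky's density theorem, applied to $k\oplus0$, gives $\inf_{c\in\mathcal C}\tau(c^2)=0$. The expression $\tau(c^2)$ is convex in $c$, and is continuous and affine in $\tau$. The minimax theorem now gives $\inf_{c\in\mathcal C}\un c=0$.
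\end{proof}

\begin{df}
Let $\cF\subseteq A$ be a finite set of contractions and let $\ep>0$. Let $\cG\supseteq\cF$ be a finite self-adjoint set of contractions in $A$, and let $0<\delta\leq\ep$. We call $(\cG,\delta)$ \emph{adapted} to $(\cF,\ep)$ if the following holds. Whenever $\beta\in\Aut(A)$ and $k\in\mathcal B(H)$ is a projection with $\|[k,\beta(g)]\|\leq6\delta$ for all $g\in\cG$, there are unitaries $u_n\in A$ such that
\[u_n\to1-2k\text{ strongly},\qquad\un{u_n-1}\to0,\qquad\|[u_n,\beta(a)]\|\leq\ep\ \text{ for all }a\in\cF.\]
\end{df}

\begin{lma}\label{lma:adapted}
Every $(\cF,\ep)$ admits an adapted pair. If $\cF=\emptyset$, one may take $\cG=\emptyset$.
\end{lma}
\begin{proof}
If $\cF=\emptyset$, take $u_n=\exp(i\pi c_n)$ with $c_n$ as in Lemma~\ref{lma:kap}. In general, apply \ref{F3} with tolerance $\ep/(2\pi)$. Let $\cG$ consist of the elements of $\cF$, the $x_j$, and their adjoints, and set $\delta=\ep/(24\pi N)$.

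Given $\beta$ and $k$, put $y_j=\beta(x_j)$. The self-adjoint operator
\[k'=k-\sum_jy_jky_j^*=\sum_j[k,y_j]y_j^*\]
has norm at most $6N\delta=\ep/(4\pi)$. Choose $c_n\to k$ and $c_n'\to k'$ as in Lemma~\ref{lma:kap}, and set $b_n=\sum_jy_jc_ny_j^*+c_n'$. The sequence $(b_n)_n$ is bounded and converges strongly to $k$, and $\un{b_n}\to0$. For $a\in\cF$,
\[\|[b_n,\beta(a)]\|\leq\frac{\ep}{2\pi}+2\cdot\frac{\ep}{4\pi}=\frac\ep\pi.\]
The unitaries $u_n=\exp(i\pi b_n)$ are as required.
\end{proof}

\subsection{Extending partial implementations}
We will construct an automorphism together with a unitary which implements it, one finite-rank piece at a time.

\begin{df}
A \emph{stage} is a tuple $(\beta,v,\cF,\ep)$, where $\beta\in\Aut(A)$ and $v\in\mathcal B(H)$ is a finite-rank partial isometry, such that for some $(\cG,\delta)$ adapted to $(\cF,\ep)$ we have
\[\|vg-\beta(g)v\|\leq\delta\quad\text{for all }g\in\cG.\]
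\end{df}

In this situation $(\beta^{-1},v^*,\beta(\cF),\ep)$ is also a stage, witnessed by $(\beta(\cG),\delta)$. We call it the \emph{inverse} stage. The point of the next proposition is that the new piece of $v$ can be sent to a subspace which has not been used before.

\begin{prop}\label{prop:ext}
Let $(\beta,v,\cF,\ep)$ be a stage. Let $\cF'\subseteq A$ be a finite set of contractions, let $\ep',\eta>0$, and let $e,f\in\mathcal B(H)$ be finite-rank projections. Then there are a unitary $u\in A$ and a finite-rank partial isometry $y$ such that
\begin{enumerate}
\item $\un{u-1}<\eta$, and $\|[u,\beta(a)]\|\leq\ep$ for all $a\in\cF$,
\item $y^*y\perp v^*v$, $\ yy^*\perp f\vee vv^*$, and $v^*v+y^*y\geq e$,
\item $(\Ad(u)\circ\beta,v+y,\cF',\ep')$ is a stage.
\end{enumerate}
\end{prop}
\begin{proof}
Let $(\cG,\delta)$ witness the given stage, and let $(\cG',\delta')$ be adapted to $(\cF',\ep')$. Set $\vartheta=\min\{\delta/2,\delta'/4\}$. By \ref{F1} there is a finite-rank projection $d\geq e\vee v^*v$ with $\|[d,g]\|<\vartheta$ for all $g\in\cG\cup\cG'$.

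Apply \ref{F2} to the map $b\mapsto d\beta^{-1}(b)d$. We get partial isometries $w$ with $w^*w=d$ and $ww^*\perp f\vee vv^*$, for which $w^*\beta(b)w$ is arbitrarily close to $dbd$ on any given finite set. For $g\in\cG\cup\cG'$, the operator $(\beta(g)w-wgd)^*(\beta(g)w-wgd)$ is then arbitrarily close to $dg^*(1-d)gd$, whose norm is less than $\vartheta^2$. Also $\|wg-wgd\|<\vartheta$. We may therefore fix $w$ so that
\begin{equation}\label{eq:w}
\|wg-\beta(g)w\|\leq2\vartheta\quad\text{for all }g\in\cG\cup\cG'.
\end{equation}

Set $t=vw^*$. This is a partial isometry with orthogonal initial and final projections, namely $wv^*vw^*$ and $vv^*$. For $g\in\cG$ we have $\|[t,\beta(g)]\|\leq\delta+2\vartheta\leq2\delta$. Thus
\[k=\tfrac12(t^*t+tt^*-t-t^*)\]
is a projection with $\|[k,\beta(g)]\|\leq6\delta$ for all $g\in\cG$. The symmetry $1-2k$ agrees with $t$ on the range of $t^*t$, and is the identity on the range of $1-t^*t-tt^*$. Hence
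\[(1-2k)w=v+y,\quad\text{where }y=w(d-v^*v).\]
This $y$ satisfies (2). Since $(\cG,\delta)$ is adapted and $w$ has finite rank, there is a unitary $u\in A$ which satisfies (1) and $\|uw-(v+y)\|\leq\vartheta$. For $g\in\cG'$, using \eqref{eq:w}, we get
\[\|(v+y)g-u\beta(g)u^*(v+y)\|\leq2\vartheta+\|u(wg-\beta(g)w)\|\leq4\vartheta\leq\delta'.\]
This proves (3).
\end{proof}

\begin{prop}\label{prop:ping}
Let $\alpha_1,\alpha_2\in\Aut(A)$ and let $\xi\in H$ be a unit vector. Then there are $\beta_1,\beta_2\in\Aut(A)$ and unitaries $V_1,V_2\in\mathcal B(H)$ such that
\begin{enumerate}
\item $\beta_i=\lim_m\Ad(w_{i,m})\circ\alpha_i$ pointwise, for unitaries $w_{i,m}\in A$ which form a $\un{\cdot}$-Cauchy sequence,
\item $V_iaV_i^*=\beta_i(a)$ for all $a\in A$, and $V_i\xi=\xi$,
\item $\|V_1\zeta-\zeta\|+\|V_2\zeta-\zeta\|\geq\frac12\|\zeta\|$ for all $\zeta\perp\xi$.
\end{enumerate}
\end{prop}
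\begin{proof}
Let $p$ be the projection onto $\C\xi$. Let $(a_m)_{m\geq0}$ be dense in the unit ball of $A$, and let $(e_m)_{m\geq0}$ be finite-rank projections increasing to $1$. For $i=1,2$ we construct stages
\[\Sigma_{i,m}=(\beta_{i,m},v_{i,m},\cF_{i,m},2^{-m}),\]
starting from $\Sigma_{i,0}=(\alpha_i,p,\emptyset,1)$.

At step $m$ we treat $i=1$ and then $i=2$. Each time we apply Proposition~\ref{prop:ext} with $\ep'=2^{-m-1}$, $\eta=2^{-m}$ and $e=e_m$. For $f$ we take the supremum of the initial and final projections of all the partial isometries constructed so far, for both values of $i$.
\begin{itemize}
\item If $m$ is even, we apply the proposition to $\Sigma_{i,m}$ with $\cF'=\cF_{i,m}\cup\{a_0,\ldots,a_m\}$. The result is $\Sigma_{i,m+1}$, and $v_{i,m+1}=v_{i,m}+y_{i,m}$.
\item If $m$ is odd, we apply it to the inverse of $\Sigma_{i,m}$ with $\cF'=\beta_{i,m}(\cF_{i,m})\cup\{a_0,\ldots,a_m\}$. The inverse of the result is $\Sigma_{i,m+1}$, and $v_{i,m+1}=v_{i,m}+y_{i,m}^*$.
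\end{itemize}

We first prove convergence, omitting the index $i$. For each $a\in\cF_m$ there is $a'\in\cF_{m+1}$ with
\[\|a-a'\|+\|\beta_m(a)-\beta_{m+1}(a')\|\leq2^{-m}.\]
Indeed, take $a'=a$ if $m$ is even, and $a'=\beta_{m+1}^{-1}(\beta_m(a))$ if $m$ is odd. Iterating, for $l>m$ we find $a'\in\cF_l$ with $\|a-a'\|+\|\beta_m(a)-\beta_l(a')\|\leq2^{1-m}$. It follows that
\[\|\beta_l(a)-\beta_m(a)\|\leq2^{1-m}\quad\text{and}\quad\|\beta_l^{-1}(b)-\beta_m^{-1}(b)\|\leq2^{1-m}\]
for all $a\in\cF_m$ and $b\in\beta_m(\cF_m)$. Each $a_k$ belongs to $\cF_m$ for all large odd $m$, and to $\beta_m(\cF_m)$ for all large even $m$. So $(\beta_m)_m$ and $(\beta_m^{-1})_m$ converge pointwise, and $\beta=\lim_m\beta_m$ is an automorphism.

At each step, $\beta_{m+1}=\Ad(u')\circ\beta_m$, where $u'=u$ if $m$ is even and $u'=\beta_m(u^*)$ if $m$ is odd. In both cases $\un{u'-1}<2^{-m}$, which gives (1).

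The partial isometries $v_m$ extend one another, and their initial and final projections increase to $1$. They converge strongly to a unitary $V$ with $V\xi=\xi$. For large odd $m$ we have $\|v_ma_k-\beta_m(a_k)v_m\|\leq2^{-m}$. Passing to the limit gives (2).

It remains to prove (3). By the choice of $f$, the projections $y_{i,m}y_{i,m}^*$, for all $i$ and $m$, are orthogonal to each other and to $p$. Set
\[P_i=\sum_{m\text{ even}}y_{i,m}y_{i,m}^*\quad\text{and}\quad Q_i=\sum_{m\text{ odd}}y_{i,m}y_{i,m}^*.\]
Then $P_1+Q_1+P_2+Q_2\leq1$. Since $V_i=p+\sum_{m\text{ even}}y_{i,m}+\sum_{m\text{ odd}}y_{i,m}^*$, we have
\[V_i(1-p-Q_i)V_i^*=P_i.\]
For a unit vector $\zeta\perp\xi$, this yields
\[1-\langle(P_i+Q_i)\zeta,\zeta\rangle=\langle P_iV_i\zeta,V_i\zeta\rangle-\langle P_i\zeta,\zeta\rangle\leq2\|V_i\zeta-\zeta\|.\]
The left-hand sides for $i=1,2$ add up to at least $1$, which proves (3).
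\end{proof}

Theorem~\ref{tE} is the case of the following result in which $\Gamma$ is free or trivial.

\begin{thm}\label{thm:free}
Let $A$ be a simple, separable, unital, nuclear, quasidiagonal, infinite-dimensional $C^*$-algebra. Let $G=\F_2*\Gamma$ for a countable group $\Gamma$, and let $\alpha\colon G\to\Aut(A)$ be an action. Then there is an action $\beta\colon G\to\Aut(A)$ such that
\begin{enumerate}
\item $\beta_g\circ\alpha_g^{-1}$ is approximately inner for every $g\in G$,
\item the extensions of $\alpha$ and $\beta$ to the uniform tracial completion differ by a unitary cocycle, and
\item $F(A\rtimes_{\beta,r}G)$ has a character.
\end{enumerate}
In particular, $\beta$ is not equivariantly $\Z$-stable and its crossed products are not $\Z$-stable.
\end{thm}
\begin{proof}
Let $s_1,s_2$ be free generators of $\F_2$, and apply Proposition~\ref{prop:ping} to $\alpha_{s_1}$ and $\alpha_{s_2}$. Define $\beta$ by $\beta_{s_i}=\beta_i$ and $\beta|_\Gamma=\alpha|_\Gamma$. The approximately inner automorphisms form a normal subgroup, so (1) holds. The sequence $(w_{i,m})_m$ defines a unitary $w_i$ in the uniform tracial completion, where $\beta_{s_i}=\Ad(w_i)\circ\alpha_{s_i}$. Since $G$ is a free product, there is an $\alpha$-cocycle which is trivial on $\Gamma$ and takes the value $w_i$ at $s_i$. This proves (2).

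Let $V$ be the representation of $\F_2$ with $V_{s_i}=V_i$. Represent $B=A\rtimes_{\beta,r}G$ on $H\otimes\ell^2(G)$ by
\[a(\zeta\otimes\delta_g)=\beta_g^{-1}(a)\zeta\otimes\delta_g\quad\text{and}\quad u_h(\zeta\otimes\delta_g)=\zeta\otimes\delta_{hg}.\]
For $h\in\F_2$, the unitary $\zeta\otimes\delta_g\mapsto V_h\zeta\otimes\delta_{gh^{-1}}$ commutes with $B$. Its product with $u_h$ is $W_h=V_h\otimes c_h$, where $c$ is again the conjugation representation. Thus $\Delta_W$, formed with $S=\{s_1,s_2\}$, belongs to $C^*(B\cup B')$.

On $H\otimes\delta_e$, Proposition~\ref{prop:ping} shows that $\Delta_W$ annihilates $\xi\otimes\delta_e$ and is at least $\frac18$ on its orthogonal complement. The centralizer in $G$ of a nontrivial element of $\F_2$ lies in $\F_2$ and is cyclic. Hence the conjugation action of $\F_2$ on $G\setminus\{e\}$ has trivial or cyclic stabilizers. Lemma~\ref{lma:gap}, applied to $\F_2$, shows that $\Delta_W\geq\kappa$ on $H\otimes\ell^2(G\setminus\{e\})$. Now (3) follows from Lemma~\ref{lma:rankone}, and the last assertion from Lemma~\ref{lma:char}.
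\end{proof}

\end{document}
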